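\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\CC{\mathcal C}
\def\BB{\mathcal B}
\def\wh{\widehat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Tor}{Tor}

\title{Complexes, $L^2$-Betti numbers and the Hanna Neumann inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The strengthened Hanna Neumann inequality is proved in every dimension:
top-dimensional $L^2$-Betti numbers are submultiplicative under intersection, for
arbitrary subgroups of a locally indicable group or of a torsion-free virtually
compact special group. The underlying theorem on pullbacks shows that Mineyev's
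submultiplicativity problem for left-orderable groups is equivalent to the Atiyah
conjecture for those groups. A linear version gives the inequality for modules over
free group algebras, over any field.
\end{abstract}

\section*{Introduction}

Ever since Stallings \cite{St}, intersections of subgroups of a free group have been
studied through pullbacks of graphs. Everitt \cite{Ev}, for example, bounds the
reduced rank of a pullback by the product of the reduced ranks of its factors, plus
an error term that depends on the sizes of the graphs. That no error term is needed
was the strengthened Hanna Neumann conjecture, now a theorem of Friedman \cite{Fr}
and Mineyev \cite{Mi}. Mineyev also saw that the statement makes sense for complexes
of any dimension, once reduced rank is replaced by the von Neumann dimension of the
space of square-summable cycles, and he asked when it is true \cite{Mi0,Mi}. He proved
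it for left-orderable groups under an analytic hypothesis, the deep-fall property,
which he verified for graphs.

We show that the dimension plays no role. What matters is the integrality predicted
by the Atiyah conjecture. The inequality for pullbacks holds in all dimensions for a
large class of groups (Theorem \ref{pullback}), and it holds for all left-orderable
groups exactly when the Atiyah conjecture does (Corollary \ref{equiv}). In algebraic
terms (Theorem \ref{groups}), let $G$ be locally indicable, or torsion-free and
virtually compact special, and of cohomological dimension at most $d$. Then
\[
\sum_{HgK} b_d^{(2)}(H\cap gKg^{-1})\ \le\ b_d^{(2)}(H)\,b_d^{(2)}(K)
\]
for all subgroups $H$ and $K$. The case $d=1$ is the Friedman--Mineyev theorem.
Background is collected in \S\ref{prelim}, the main construction is in
\S\ref{finite}, and \S\ref{pullbacks} applies it to pullbacks. We translate into
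group theory in \S\ref{dictionary}, and pass from subgroups to modules in
\S\ref{modules} (Theorem \ref{tensor}).

\section{Preliminaries from the $\ell^2$-topology of complexes}\label{prelim}

Groups, and the sets they act on, are countable. If $G$ acts freely on a set $S$,
then a closed invariant subspace $E\subset\ell^2(S)$ has \emph{von Neumann dimension}
$\dim_GE=\sum_\sigma\langle p\sigma,\sigma\rangle$, where $p$ is the orthogonal
projection onto $E$ and $\sigma$ runs over orbit representatives. A quotient $E/E'$
is measured by identifying it with the orthogonal complement of $E'$ in $E$. We use
the following standard facts \cite[\S1.1]{Lu}.
\begin{enumerate}
\item[(D1)] $\dim_GE=0$ only if $E=0$, and
$\dim_GE=\dim_G\ker T+\dim_G\overline{\im T}$ for a bounded equivariant map $T$ from
$E$ to another such space.
\item[(D2)] Let $S$ be the disjoint union of sets $S_i$, indexed by a $G$-set $I$
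with stabilizers $G_i$, so that $gS_i=S_{gi}$. If $E=\bigoplus E_i$ with
$E_i\subset\ell^2(S_i)$, then $\dim_GE=\sum_{i\in G\backslash I}\dim_{G_i}E_i$.
\item[(D3)] If $G_0\le G$ has finite index $q$, then $\dim_{G_0}E=q\dim_GE$.
\end{enumerate}

A \emph{matrix over $G$} is an equivariant linear map $T:\Q S\to\Q S'$, where $S,S'$
are free $G$-sets and $S$ has finitely many orbits. It extends to a bounded operator
$\ell^2(S)\to\ell^2(S')$, and we put $\rk T=\dim_G\overline{\im T}$. If $T'$ is a
second matrix with the same target, then $T$ induces a map with dense image from
$\ell^2(S)$ to $\overline{\im T+\im T'}/\overline{\im T'}$. Writing $(T\ T')$ for the
two matrices side by side, (D1) gives
\begin{equation}\label{preimage}
\dim_G T^{-1}\bigl(\overline{\im T'}\bigr)=|G\backslash S|-\rk(T\ T')+\rk T'.
\end{equation}

For a positive integer $q$, call $G$ \emph{$q$-integral} if every matrix over $G$ has
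rank in $\frac1q\Z$. When $q=1$ we say \emph{integral}; this is the assertion of the
Atiyah conjecture over $\Q$ for a torsion-free group. For a $G$-set $I$, the wreath
product $\Z\wr_IG$ is the semidirect product of the free abelian group on $I$ with
$G$. Call $G$ \emph{stably $q$-integral} if $\Z\wr_IG$ is $q$-integral for every $I$.
Recall that a group is \emph{locally indicable} if each of its non-trivial finitely
generated subgroups maps onto $\Z$.

\begin{proposition}\label{class}
Suppose that $G$ has a locally indicable normal subgroup $N$ with $G/N$ torsion-free
and elementary amenable. Then $G$ is stably integral, and any group containing $G$
with finite index $q$ is stably $q$-integral.
\end{proposition}

\begin{proof}
We quote two theorems. Locally indicable groups are integral, by Jaikin-Zapirain and
L\'opez-\'Alvarez \cite{JL}. A group is integral if it has an integral normal
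subgroup with torsion-free elementary amenable quotient, by Linnell \cite{Li} (see
\cite[\S3]{Sc}). Local indicability is closed under extensions, so $\Z\wr_IN$ is
locally indicable. It is normal in $\Z\wr_IG$ with quotient $G/N$, and the first claim
follows. If $G$ has index $q$ in $G'$, then $\Z\wr_IG$ has index $q$ in $\Z\wr_IG'$,
and (D3) gives the second.
\end{proof}

The hypothesis holds with $N=G$ for free groups, limit groups, right-angled Artin
groups and torsion-free one-relator groups \cite{Ho}. It also holds for every
torsion-free virtually compact special group $G$. Such a group has a normal subgroup
$G_0$ of finite index that embeds in a right-angled Artin group, and Schreve
\cite{Sch} shows that $G\to G/G_0$ factors through a torsion-free elementary amenable
quotient, whose kernel we take for $N$. By \cite{Ag,Wi} this includes all torsion-free
cubulated hyperbolic groups, and in particular the torsion-free finitely presented
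$C'(1/6)$ groups.

We treat complexes combinatorially. A \emph{$G$-complex} $X$ is a sequence of free
$G$-sets $X^n$ $(n\ge0)$, the \emph{$n$-cells}, with equivariant linear maps
$\partial:\Q X^n\to\Q X^{n-1}$ such that $\partial^2=0$. The examples to keep in mind
are CW complexes whose cells are freely permuted by $G$, and free resolutions over
$\Q G$. A \emph{subcomplex} is a set of cells whose span is preserved by $\partial$.
For $H\le G$, it is \emph{$H$-finite} if it is a union of finitely many $H$-orbits.

Fix $d\ge1$, and assume that $X$ has finitely many orbits of $(d+1)$-cells, possibly
none. Let $B\subset\ell^2(X^d)$ be the closed span of the boundaries of these cells.
An $H$-finite subcomplex $S$ has a space of $\ell^2$-cycles
$\CC(S)=\ker\bigl(\partial:\ell^2(S^d)\to\ell^2(S^{d-1})\bigr)$, containing the
subspace $\BB(S)=\CC(S)\cap B$. Put
\[
z_d(S;H)=\dim_H\CC(S),\qquad v_d(S;H)=\dim_H\CC(S)/\BB(S).
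\]
Thus $v_d$ measures the cycles of $S$ that remain visible in the reduced
$\ell^2$-homology of $X$. Both numbers increase with $S$, by (D1). They agree if $X$
has no $(d+1)$-cells. Hence a theorem about $v_d$ gives one about $z_d$, for any $X$,
on passing to $d$-skeleta.

Following Mineyev \cite{Mi}, a \emph{leafage} in $X$ is a family $Y=(Y_i)_{i\in I}$
of subcomplexes, the \emph{leaves}, indexed by a $G$-set so that $gY_i=Y_{gi}$. We
also write $Y$ for the disjoint union of the leaves, a $G$-complex with cells
$(i,\sigma)$, $\sigma\in Y_i$. Any equivariant map of complexes that embeds each
connected component as a subcomplex gives a leafage. Call $Y$ \emph{finite} if it has
finitely many orbits of cells. In that case each $Y_i$ is $G_i$-finite, and each cell
of $X$ lies in boundedly many leaves. We put $\CC(Y)=\bigoplus\CC(Y_i)$ and
$\BB(Y)=\bigoplus\BB(Y_i)$, and define
\begin{equation}\label{leaves}
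z_d(Y)=\dim_G\CC(Y),\qquad
v_d(Y)=\dim_G\CC(Y)/\BB(Y)=\sum_{i\in G\backslash I}v_d(Y_i;G_i),
\end{equation}
the last equality being (D2). The number $z_d(Y)$ is Mineyev's $a_d^{(2)}(Y;G)$.

The \emph{pullback} of leafages $Y=(Y_i)_{i\in I}$ and $Z=(Z_j)_{j\in J}$ is the
leafage
\[
Y\times_XZ=(Y_i\cap Z_j)_{(i,j)\in I\times J},
\]
which is finite when $Y$ and $Z$ are. Suppose that $X$ is the Cayley tree of a free
group and the leaves of $Y$ are the translates of the minimal subtree of a finitely
generated subgroup $H\ne1$, indexed by $G/H$. Then $G\backslash Y$ is the Stallings
core of $H$, we have $z_1(Y)=\rk H-1$, and our pullback covers the usual one.

\section{Finite leafages}\label{finite}

Throughout this section $G$ is stably $q$-integral and $Y=(Y_i)_{i\in I}$ is a finite
leafage. Cycles on different leaves can cancel when they are pushed into $X$. To
prevent this we weight each leaf by its own indeterminate, and we ask how many
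independent weightings are needed to recover the original cycles.

Cutting down a kernel by generic linear forms is the idea behind Friedman's
$\rho$-kernels \cite{Fr}, and it is developed for modules in \cite{Ja,AJ}. The point
here is to make the indeterminates into group elements, so that integrality applies
to them.

Let $\Lambda$ be the free abelian group on symbols $t_{i,s}$ $(i\in I,\ s\ge1)$, with
$G$ acting by $gt_{i,s}=t_{gi,s}$. The group $W=\Lambda\rtimes G$ is $q$-integral by
hypothesis. If $K\le G$ and $S$ is a free $K$-set, then $\Lambda\rtimes K$ acts freely
on $\Lambda\times S$ by $(\mu,g)(\lambda,\sigma)=(\mu+g\lambda,g\sigma)$. For a closed
$K$-invariant subspace $E\subset\ell^2(S)$, let $\wh E\subset\ell^2(\Lambda\times S)$
be the space of square-summable functions $\Lambda\to E$. Using orbit representatives
of the form $(0,\sigma)$ we see that
\begin{equation}\label{hat}
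\dim_{\Lambda\rtimes K}\wh E=\dim_KE.
\end{equation}

In this way $\Lambda\times Y$ and $\Lambda\times X$ are $W$-complexes, with $\partial$
acting on the second factor. For each $s\ge1$ the rule
\[
(\lambda,i,\sigma)\longmapsto(\lambda+t_{i,s},\,\sigma)
\]
is a $W$-equivariant chain map $\Lambda\times Y\to\Lambda\times X$. In dimension $d$
it is a matrix $\Phi_s$ over $W$. If we write an element
$c\in\ell^2(\Lambda\times Y^d)$ in terms of its components
$c_i(\lambda)\in\ell^2(Y_i^d)$, then
\begin{equation}\label{phi}
(\Phi_sc)(\lambda)=\sum_{i\in I}c_i(\lambda-t_{i,s}),
\end{equation}
the sum being finite at each cell of $X$. Define closed $W$-invariant subspaces
\[
N_s=\{c\in\wh\CC(Y):\ \Phi_1c,\ldots,\Phi_sc\in\wh B\}\qquad(s\ge0).
\]
An element of $\wh\BB(Y)$ with just one non-zero component lies in every $N_s$, and
such elements span a dense subspace. Thus
\[
\wh\CC(Y)=N_0\supset N_1\supset N_2\supset\cdots\supset\wh\BB(Y).
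\]

\begin{lemma}\label{discrete}
$\dim_WN_s\in\frac1q\Z$ for all $s$.
\end{lemma}

\begin{proof}
Consider the matrix
\[
T=(\partial,\Phi_1,\ldots,\Phi_s):\ \ell^2(\Lambda\times Y^d)\longrightarrow
\ell^2(\Lambda\times Y^{d-1})\oplus\ell^2(\Lambda\times X^d)^s.
\]
Let $T'$ send $(x_1,\ldots,x_s)\in\ell^2(\Lambda\times X^{d+1})^s$ to
$(0,\partial x_1,\ldots,\partial x_s)$. This too is a matrix over $W$, as $X$ has
finitely many orbits of $(d+1)$-cells, and $\overline{\im T'}=0\oplus\wh B^s$. So
$N_s=T^{-1}(\overline{\im T'})$, and (\ref{preimage}) applies.
\end{proof}

\begin{lemma}\label{strict}
If $N_{s+1}=N_s$, then $N_s=\wh\BB(Y)$.
\end{lemma}

The reason is that $N_s$ is defined without reference to the next set of
indeterminates, so these keep the leaves apart.

\begin{proof}
Let $\Lambda_s\le\Lambda$ be generated by the $t_{i,u}$ with $u\le s$. Multiplication
by the characteristic function of a coset of $\Lambda_s$ preserves $\wh\CC(Y)$ and
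$\wh B$, and commutes with $\Phi_1,\ldots,\Phi_s$ by (\ref{phi}). It therefore
preserves $N_s$, and it is enough to consider a $c\in N_s$ supported on a single
coset.

Let $\lambda$ lie in this coset and let $i\in I$. For $i'\ne i$, the element
$\lambda+t_{i,s+1}-t_{i',s+1}$ lies outside the coset. Hence (\ref{phi}) gives
\[
(\Phi_{s+1}c)(\lambda+t_{i,s+1})=c_i(\lambda).
\]
The left side is in $B$, since $c\in N_{s+1}$. Thus $c_i(\lambda)\in\BB(Y_i)$ for all
$i$ and $\lambda$.
\end{proof}

\begin{proposition}\label{separate}
There is an integer $r$ with $0\le r\le q\,v_d(Y)$ and $N_r=\wh\BB(Y)$.
\end{proposition}

\begin{proof}
If $N_s\ne\wh\BB(Y)$, then $N_{s+1}$ is a proper subspace of $N_s$ by Lemma
\ref{strict}. Its dimension is smaller by (D1), and smaller by at least $1/q$ by Lemma
\ref{discrete}. By (\ref{hat}), the total drop in dimension from $N_0$ to $\wh\BB(Y)$
is the finite number $v_d(Y)$.
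\end{proof}

\section{Pullbacks}\label{pullbacks}

\begin{theorem}\label{pullback}
Let $G$ be stably $q$-integral and let $Y,Z$ be finite leafages in a $G$-complex $X$.
Then for every $d\ge1$,
\[
z_d(Y\times_XZ)\le q\,z_d(Y)\,z_d(Z).
\]
If $X$ has finitely many orbits of $(d+1)$-cells, then also
\[
v_d(Y\times_XZ)\le q\,v_d(Y)\,v_d(Z).
\]
In particular both hold with $q=1$ for the groups $G$ of Proposition \ref{class}.
\end{theorem}

The part of the pullback over a single leaf of $Z$ sits inside $Y$, where the
weightings of \S\ref{finite} detect its cycles. The weighted sums are then cycles on
that leaf.

\begin{proof}
It suffices to prove the second inequality. Take $\Lambda$, the $\Phi_s$ and $r$ for
$Y$ as in \S\ref{finite}. Fix a leaf $Z_j$, let $K=G_j$, and put
\[
Y[j]=(Y_i\cap Z_j)_{i\in I}.
\]
This is a finite leafage for the group $K$. It is a subcomplex of $Y$, so that
\begin{equation}\label{inside}
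\CC(Y[j])\subset\CC(Y),\qquad\BB(Y[j])=\CC(Y[j])\cap\BB(Y).
\end{equation}
The chain map defining $\Phi_s$ restricts to a chain map
$\Lambda\times Y[j]\to\Lambda\times Z_j$ between $(\Lambda\rtimes K)$-complexes with
finitely many orbits of cells. It therefore sends $\ell^2$-cycles to $\ell^2$-cycles,
and $\Phi_1,\ldots,\Phi_r$ together give a bounded $(\Lambda\rtimes K)$-equivariant map
\[
\wh\CC(Y[j])\longrightarrow\bigl(\wh\CC(Z_j)/\wh\BB(Z_j)\bigr)^r.
\]
The kernel is $\wh\CC(Y[j])\cap N_r$, which is $\wh\BB(Y[j])$ by Proposition
\ref{separate} and (\ref{inside}). From (D1) and (\ref{hat}) we get
\[
\dim_K\CC(Y[j])/\BB(Y[j])\le r\,v_d(Z_j;K).
\]
The pullback is the disjoint union of the $Y[j]$. Summing over orbit representatives
$j$ and using (D2) gives $v_d(Y\times_XZ)\le r\,v_d(Z)$, and $r\le q\,v_d(Y)$.
\end{proof}

Integrality is not merely a convenience of the proof.

\begin{proposition}\label{converse}
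Fix $d\ge2$. Suppose that $z_d(Y\times_XZ)\le z_d(Y)z_d(Z)$ for all finite leafages in
all free cocompact $G$-CW complexes $X$. Then $G$ is integral.
\end{proposition}

\begin{proof}
After clearing denominators, any matrix over $G$ is the boundary map in dimension $d$
of such an $X$. To see this, start with the graph on the vertex set $G$ having one
orbit of edges for each group element that occurs in the matrix. Attach at the
vertices one orbit of $(d-1)$-spheres for each row, and then one orbit of $d$-cells
for each column, along the combination of spheres that the column prescribes. The
components of $X$ form a leafage whose pullback with itself is again $X$, so
$z_d(X)\le z_d(X)^2$. Thus \emph{a matrix with non-zero kernel has a kernel of
dimension at least $1$}.

Now let $T$ be any matrix, and let $T_0$ be an injective square submatrix of the
largest possible size $k\ge0$, which we may place in the top left corner. Choose a
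further column. The $k\times(k+1)$ submatrix obtained by extending $T_0$ into this
column has rank $k$, so its kernel $E$ has dimension $1$. Adding any further row gives
a square matrix whose kernel is contained in $E$ and is non-zero by the choice of $k$.
That kernel has dimension at least $1$, so it is all of $E$. The first $k$ columns of
$T$ together with the chosen one therefore form a matrix with kernel $E$ and rank $k$.
As the first $k$ columns already have rank $k$, the closure of their image contains
the image of the chosen column. This holds for every choice, so $\rk T=k$.
\end{proof}

\begin{corollary}\label{equiv}
Consider a class of groups closed under $G\mapsto\Z\wr_IG$, such as the left-orderable
groups. The inequality $z_d(Y\times_XZ)\le z_d(Y)z_d(Z)$ holds for all $d$, all groups
in the class and all finite leafages if and only if every group in the class is
integral.
\end{corollary}

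\begin{proof}
If all the groups in the class are integral then they are all stably integral, and
Theorem \ref{pullback} applies. The converse is Proposition \ref{converse}.
\end{proof}

For an individual group, we do not know whether ``stably'' can be omitted from the
hypothesis of Theorem \ref{pullback}.

\section{Groups and the topological dictionary}\label{dictionary}

Let $X$ be a free resolution of $\Q$ over $\Q G$, regarded as a $G$-complex, with
finitely many orbits of $(d+1)$-cells. A subgroup $H$ and an $H$-finite subcomplex $S$
give the finite leafage $(gS)_{gH\in G/H}$. In the pullback of two such leafages,
orbits of leaves correspond to double cosets, and stabilizers of leaves to
intersections of conjugates. For any $H\le G$ define
\[
v_d(H)=\sup\{v_d(S;H):\ S\subset X\text{ is $H$-finite}\}.
\]
We compare this with the $L^2$-Betti number
$b_d^{(2)}(H)=\dim_{\mathcal N(H)}H_d(H;\mathcal N(H))$, where $\mathcal N(H)$ is the
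group von Neumann algebra. It is defined for every group \cite[Chapter 6]{Lu}.

\begin{lemma}\label{top}
If $\cd_\Q G\le d$, then $X$ can be chosen with no cells above dimension $d$, and then
$v_d(H)=b_d^{(2)}(H)$ for all $H\le G$.
\end{lemma}

\begin{proof}
Truncating a free resolution gives one of length $d$ whose last term is projective.
Adding a free module of infinite rank in dimensions $d$ and $d-1$ makes this term free
\cite[\S VIII.2]{Br}. The resulting $X$ is also a free resolution over $\Q H$, so
$H_d(H;\mathcal N(H))$ is the kernel of $\partial$ on
$\mathcal N(H)\otimes_{\Q H}\Q X^d$. This is the directed union of the corresponding
kernels for the $H$-finite subcomplexes $S$, and these have dimensions
$z_d(S;H)=v_d(S;H)$ by \cite[Theorem 6.24]{Lu}. The dimension of a directed union is
the supremum of the dimensions \cite[Theorem 6.7]{Lu}.
\end{proof}

The other case of interest is where $G$ and $H$ are of type $FP_{d+1}$ and $X$ has
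finitely many orbits of cells in each dimension up to $d+1$. Comparing $X$ with such a
resolution for $H$ shows that $v_d(H)$ is then the dimension of the closure of the
image of the reduced $\ell^2$-homology of $H$ in that of $G$.

Here is the translation of Theorem \ref{pullback}. No finiteness is required of the
subgroups, and $0\cdot\infty=0$.

\begin{theorem}\label{groups}
Let $G$ be stably $q$-integral and let $H,K$ be any subgroups. Then
\[
\sum_gv_d(H\cap gKg^{-1})\le q\,v_d(H)\,v_d(K),
\]
where $g$ runs over representatives of $H\backslash G/K$. If $\cd_\Q G\le d$, then
\[
\sum_gb^{(2)}_d(H\cap gKg^{-1})\le q\,b^{(2)}_d(H)\,b^{(2)}_d(K).
\]
One can take $q=1$ if $G$ is locally indicable, or torsion-free and virtually compact
special. If $G$ has a subgroup of finite index of one of these kinds, one can take $q$
to be the index.
\end{theorem}

\begin{proof}
Let $g_1,\ldots,g_n$ represent distinct double cosets, put $C_l=H\cap g_lKg_l^{-1}$,
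and choose a $C_l$-finite subcomplex $S_l$ for each $l$. Then $Y_0=\bigcup_lHS_l$ is
$H$-finite and $Z_0=\bigcup_lKg_l^{-1}S_l$ is $K$-finite. Let $Y$ and $Z$ be the
leafages they give, indexed by $G/H$ and $G/K$. The indices $(H,g_lK)$ of the pullback
lie in distinct orbits. The $l$-th has stabilizer $C_l$, and its leaf $Y_0\cap g_lZ_0$
contains $S_l$. By (\ref{leaves}) and Theorem \ref{pullback},
\[
\sum_lv_d(S_l;C_l)\le v_d(Y\times_XZ)\le q\,v_d(Y_0;H)\,v_d(Z_0;K)
\le q\,v_d(H)\,v_d(K).
\]
Taking suprema gives the first inequality. The rest is Lemma \ref{top} and Proposition
\ref{class}.
\end{proof}

Three classical statements about free groups now have counterparts in higher
dimensions. Let $G$ be stably integral with $\cd_\Q G\le d$, and write $b$ for
$b_d^{(2)}$. By (\ref{leaves}) and Lemma \ref{top}, its values on subgroups are
integers or $\infty$.

\begin{enumerate}
\item (Compare Howson \cite{How}.) \emph{If $b(H)$ and $b(K)$ are finite, then so is
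every $b(H\cap gKg^{-1})$, and it is non-zero for at most $b(H)b(K)$ double cosets.}

\item (Compare Greenberg \cite{Gr}.) \emph{If $0<b(H)<\infty$, then $H$ has index at
most $b(H)$ in its commensurator.} For $g$ in the commensurator, multiplicativity under
finite index gives $b(H\cap gHg^{-1})=|HgH/H|\,b(H)$. Now sum over these $g$ with
$K=H$.

\item (Compare H.~Neumann \cite{HN}.) \emph{Let $d=2$, and let $H$ and $K$ have finite
presentations with $m\ge1$ and $n\ge1$ relators. Then
\[
\sum_g\chi(H\cap gKg^{-1})\le(m-1)(n-1),
\]
summed over any finite set of double cosets for which the intersection is non-trivial
and has a finite classifying space.} Each such intersection is infinite, so its Euler
characteristic is $b_2^{(2)}-b_1^{(2)}\le b_2^{(2)}$. Also $b(H)\le m-\rk\partial_2$,
where $\partial_2$ is the boundary map of the Cayley complex. If $\partial_2\ne0$ then
its rank is at least $1$, and if $\partial_2=0$ then $H$ is free and $b(H)=0$. Either
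way $b(H)\le m-1$, and likewise $b(K)\le n-1$.
\end{enumerate}

The last of these is the Hanna Neumann bound with relators in place of generators. It
applies, for instance, in every torsion-free finitely presented $C'(1/6)$ group.

To place Theorem \ref{groups} among earlier results, note that $b_1^{(2)}$ of a
non-trivial free group is its rank less one. For $G$ free the theorem is therefore the
conjecture of H.~Neumann \cite{HN}, as strengthened by W.~Neumann \cite{WN} and proved
in \cite{Fr,Mi} and again in \cite{Ja}. For $G$ virtually free it gives the bound of
Klyachko and Ponfilenko \cite{KP}. The conjecture was extended to surface groups by
Antol\'{\i}n and Jaikin-Zapirain \cite{AJ}, and further to limit groups and certain
graphs of free groups; see Fisher and Morales \cite{FM}. The $L^2$-Hall property used
in those papers implies that $v_1=b_1^{(2)}$ on finitely generated subgroups, and given
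this, the inequality for surface and limit groups is an instance of the first part of
the theorem. In a different direction, Lazarovich and Munro \cite{LM} bound the rank of
an intersection of torsion-free locally quasiconvex subgroups in terms of their ranks
and the ambient group. All these results concern the rank or the first Betti number.
For $d\ge2$ we know of no earlier unconditional inequality of this kind, apart from the
case where the right side is zero.

The theorem is sharp in every dimension. Let $G$ be the direct product of $d$ copies of
the free group $F_2$, so that $b_d^{(2)}(G)=1$. For any $m,n\ge1$, map $G$ onto
$\Z/m\times\Z/n$ and let $H$ and $K$ be the kernels of the two coordinates. Then $H$,
$K$ and $H\cap K$ have $b_d^{(2)}$ equal to $m$, $n$ and $mn$. The factor $q$ is needed:
take $H=K=G=\mathrm{PSL}_2(\Z)$, where $b_1^{(2)}=1/6$ and $q=6$. Finally, $v_d$ cannot
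be replaced by $b_d^{(2)}$ below the top dimension. If $G=K=F_2\times\Z$ and $H=F_2$,
then $b_1^{(2)}(H\cap K)=1$ while $b_1^{(2)}(K)=0$.

\section{Modules}\label{modules}

The tensor product of the permutation modules on $G/H$ and $G/K$ is the direct sum,
over double cosets, of the permutation modules on $G/(H\cap gKg^{-1})$. Theorem
\ref{groups} is thus a statement about tensor products. When $G$ is
\emph{bi-orderable}, that is, has a total order invariant on both sides, the argument
extends to all modules over all fields. Free groups and right-angled Artin groups are
examples.

We need the Malcev--Neumann construction \cite[\S14]{La}. If such a $G$ acts on a field
$L$, then the formal series $\sum_gg\,l_g$ $(l_g\in L)$ with well-ordered support,
multiplied using $glg^{-1}=g(l)$, form a skew field $L((G))$. Fix a field $k$ with
trivial action and put $D=k((G))$. For a left $kG$-module $V$ define
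\[
\beta_d(V)=\dim_D\Tor_d^{kG}(D,V).
\]
Unadorned tensor products are over $k$, and $G$ acts diagonally on a tensor product of
modules.

\begin{theorem}\label{tensor}
Let $G$ be bi-orderable with $\cd_kG\le d$. Then for all $kG$-modules $M$ and $N$,
\[
\beta_d(M\otimes N)\le\beta_d(M)\,\beta_d(N).
\]
\end{theorem}

\begin{proof}
By symmetry we may suppose that $r=\beta_d(M)$ is finite. Take copies $M_1,\ldots,M_r$
of $M$, and write $m_s\in M_s$ for the copy of $m\in M$. Let $L_s$ be the field of
fractions of the symmetric algebra on $M_1\oplus\cdots\oplus M_s$, and let
$E_s=L_s((G))$. Thus $D=E_0\subset\cdots\subset E_r$, and we put $E=E_r$.

For a module $V$, the left $E$-space $E\otimes V$ is a right $G$-module via
$(x\otimes v)g=xg\otimes g^{-1}v$. Take a free resolution $P$ of $k$ over $kG$ of
length $d$, and let $\CC(V)$ be the kernel of the boundary map on
$(E\otimes V)\otimes_{kG}P_d$. As $P\otimes V$ is a free resolution of $V$, we have
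$\CC(V)\cong\Tor_d^{kG}(E,V)$, which has dimension $\beta_d(V)$ over $E$. The elements
of $\CC(V)$ are tuples with entries in $E\otimes V$. Any $k$-linear equivariant map
$E\otimes V\to E\otimes V'$, applied to the entries, sends $\CC(V)$ to $\CC(V')$.

Define $\Phi_s:E\otimes M\to E$ by $x\otimes m\mapsto xm_s$. This is $E$-linear, and it
is equivariant because $g\,(g^{-1}m)_s=m_sg$. Let $U_s\subset\CC(M)$ be the common
kernel of $\Phi_1,\ldots,\Phi_s$. It is defined by linear equations over $E_s$, so it
is spanned by tuples with entries in $E_s\otimes M$. For $s<r$ the map $\Phi_{s+1}$ is
injective on $E_s\otimes M$: compare coefficients of each $g$, noting that a $k$-basis
of $M_{s+1}$ is linearly independent over $L_s$. So $U_{s+1}\ne U_s$ unless $U_s=0$.
Since $\dim_EU_0=r$, we conclude that $U_r=0$.

For a linear form $f:N\to k$, define $\kappa_f:E\otimes N\to E$ by
\[
\Bigl(\sum_gg\,l_g\Bigr)\otimes n\longmapsto\sum_gg\,l_g\,f(gn).
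\]
This is equivariant, as $f\bigl((gh)(h^{-1}n)\bigr)=f(gn)$, and it commutes with right
multiplication by $L_r$ on $E$. The $\kappa_f$ have no common kernel. Indeed, consider
$\sum_j x_j\otimes n_j$ with the $n_j$ independent and $g$ in the support of $x_1$, and
choose $f$ with $f(gn_1)=1$ and $f(gn_j)=0$ for $j\ne1$. Applying $\kappa_f$ to the
outer factors gives equivariant maps $\kappa'_f:E\otimes M\otimes N\to E\otimes M$,
again with no common kernel, and
\[
\Phi_s\circ\kappa'_f=\kappa_f\circ(\Phi_s\otimes1).
\]
If $c\in\CC(M\otimes N)$ is killed by every $\Phi_s\otimes1$, then
$\kappa_f'c\in U_r=0$ for all $f$, and so $c=0$. The maps $\Phi_s\otimes1$ therefore
embed $\CC(M\otimes N)$ as an $E$-subspace of $\CC(N)^r$.
\end{proof}

For a free group $F$ this can be stated without homology. Submodules of free
$kF$-modules are free of well-defined rank \cite{Co}. By Lewin's theorem \cite{Le}, a
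finitely generated submodule of $(kF)^n$ spans $D^n$ if and only if it lies in no
submodule of rank less than $n$.

\begin{corollary}\label{linear}
Let $H\ne1$ be a finitely generated subgroup of a free group $F$. Let $R$ be a finitely
generated submodule of $(kF)^n$ that lies in no submodule of rank less than $n$. Then
\[
\rk_{kH}\bigl(R\cap(kH)^n\bigr)-n\ \le\ (\rk H-1)(\rk_{kF}R-n).
\]
\end{corollary}

\begin{proof}
The module $N=(kF)^n/R$ has $\beta_1(N)=\rk R-n$, since $R$ spans $D^n$. Also
$\beta_1(k[F/H])=\rk H-1$. The $kH$-module $N'=(kH)^n/(R\cap(kH)^n)$ embeds in $N$, so
$kF\otimes_{kH}N'$ embeds in $kF\otimes_{kH}N\cong k[F/H]\otimes N$. From its free
presentation, $\beta_1(kF\otimes_{kH}N')$ is at least the left side of the inequality.
As $\Tor_2$ vanishes over $kF$, passing to a submodule cannot increase $\beta_1$, and
Theorem \ref{tensor} finishes the proof.
\end{proof}

The original Hanna Neumann inequality is the case $n=1$, with $R$ generated by the
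augmentation ideal of a second subgroup. Shomroni \cite{Sh} studies analogues of the
conjecture over fields under a finite-dimensionality requirement, and points out that
the unrestricted bound is false. The hypothesis of Corollary \ref{linear} is automatic
when $N'$ is finite-dimensional, since each generator of $N'$ is then killed by a
non-zero element of $kH$. The corollary covers the infinite-dimensional case as well.

\end{document}
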